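# Linear congruences for Franel sums and finite 1-periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be an invariant vector field and $\omega$ an invariant differential on a commutative algebraic group over a number field. We call the sequence of residues $\omega(v^{[p]})\bmod p$, with $p$ running over the primes, a finite 1-period. Examples are the entries of Cartier–Manin matrices, truncated sums of algebraic power series, and the sums
$$\sum_{k=0}^{p-1}P(k)f_kt^k,\qquad f_k=\sum_{j=0}^k\binom kj^3,$$
where $P$ is a polynomial. We prove an analogue of Wüstholz's analytic subgroup theorem for finite 1-periods. It implies that a linear congruence among them either follows from three formal rules or fails for a positive proportion of the primes. As an application, we determine all linear congruences modulo $p$ among the above sums of Franel numbers.

2020 *Mathematics Subject Classification*. Primary 11A07, 11J81; Secondary 11B65, 14G17, 14L10.

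## 1. Introduction

The Franel numbers $f_n=\sum_{k=0}^n\binom nk^3$ go back to a note of Franel [Fr] from 1894, which contains the recurrence
$$(n+1)^2f_{n+1}=(7n^2+7n+2)f_n+8n^2f_{n-1}.\tag{1.1}$$
Z.-W. Sun [Su] began a systematic study of their congruences. He showed, for instance, that every prime $p>3$ satisfies
$$\sum_{k=0}^{p-1}(-1)^kf_k\equiv\Big(\frac p3\Big),\qquad \sum_{k=0}^{p-1}(-1)^kkf_k\equiv-\frac23\Big(\frac p3\Big)\pmod{p^2}.\tag{1.2}$$
Many congruences of this shape are known. We consider the converse problem of finding all of them.

To treat all primes at once, put $\mathcal A=\overline{\mathbb Q}\otimes_{\mathbb Q}\big(\prod_p\mathbb F_p\big/\bigoplus_p\mathbb F_p\big)$. An element of $\mathcal A$ is a sequence of residues $a_p\in\mathcal O_K/p\mathcal O_K$, where the number field $K$ does not depend on $p$. Two sequences are identified if they agree for all large $p$. Truncated sums behave in $\mathcal A$ like periods, and their relations are expected to come from geometry (cf. Kontsevich [Ko] and Rosen [R19]).

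For complex periods of curves, all linear relations were determined by Huber and Wüstholz [HW], using the analytic subgroup theorem [W]. In $\mathcal A$, the zero-dimensional case rests on Chebotarev's theorem (see Rosen [R20]). In dimension one, the theorems of Chudnovsky and Chudnovsky [CC], André [A] and Bost [Bo] apply when a whole subspace is stable under Frobenius, which is a much stronger hypothesis than a single congruence. Particular elements of $\mathcal A$ are studied in [LZ] and [MS]. The non-vanishing of certain finite zeta values and Fermat quotients was recently proved by Matsusaka [M] and Bachmann [Bac]. In this paper we solve the linear problem in dimension one.

A *group* will mean a connected commutative algebraic group over $\overline{\mathbb Q}$. Let $G$ be a group, let $v\in\operatorname{Lie}G$, and let $\omega\in(\operatorname{Lie}G)^*$. We view $v$ as an invariant derivation and $\omega$ as an invariant differential. Modulo a large prime $p$, the $p$-th iterate of $v$ is again an invariant derivation $v^{[p]}$. We call
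$$[G,\omega,v]:=\big(\omega(v^{[p]})\bmod p\big)_p\in\mathcal A$$
a *finite 1-period*. The following rules are immediate.

* **(R1)** $[G,\omega,v]$ is $\overline{\mathbb Q}$-linear in $\omega$ and additive in $v$.
* **(R2)** $[G,\psi^*\omega,v]=[H,\omega,\psi_*v]$ for each homomorphism $\psi:G\to H$.
* **(R3)** $[\mathbb G_a,\omega,v]=0$.

For $\lambda\in\overline{\mathbb Q}$ write $\langle\lambda\rangle=(\lambda^p)_p$. This is $\mathbb Q$-linear in $\lambda$, and $[G,\omega,\lambda v]=\langle\lambda\rangle[G,\omega,v]$. The $\overline{\mathbb Q}$-span $\mathcal F$ of all $\langle\lambda\rangle$ is a ring, and it consists of the finite 1-periods of tori. We regard its elements as the *closed forms*. They include the Legendre symbols $(\frac Dp)=\langle\sqrt D\rangle/\sqrt D$ and the characteristic functions of arithmetic progressions.

The *lower density* of a set $S$ of primes is
$$\liminf_{x\to\infty}\frac1{\log x}\sum_{p\in S,\ p\le x}\frac{\log p}p.$$
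It equals the natural density of $S$ whenever the latter exists.

Our main theorem is as follows.

**Theorem 1.1.** *Let $G$ be a group of dimension $d$, and let $v\in\operatorname{Lie}G$ and $\omega\in(\operatorname{Lie}G)^*$ satisfy $\omega(v)=0$. Then exactly one of the following holds.*

(i) *There is a connected algebraic subgroup $B$ of $G$ with $v\in\operatorname{Lie}B\subseteq\ker\omega$. In this case $\omega(v^{[p]})\equiv0\pmod p$ for all large primes $p$.*

(ii) *The primes $p$ with $\omega(v^{[p]})\not\equiv0\pmod p$ have lower density at least $1/(2d)$.*

*Remark* 1.1. Bost [Bo, Theorem 2.3] proved that a Lie subalgebra $\mathfrak h$ which is closed under $p$-th powers for almost all $p$ is algebraic. See Tang [T] for density versions. For commutative groups, Bost's theorem follows by applying Theorem 1.1 to all $v\in\mathfrak h$ and all $\omega$ vanishing on $\mathfrak h$. Theorem 1.1 assumes no subspace to be closed under $p$-th powers. It is thus related to Bost's theorem as Baker's theorem [Bak] is to the Gelfond–Schneider theorem.

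The constant $1/(2d)$ is optimal for each $d\ge2$. Let $E/\mathbb Q$ be an elliptic curve with complex multiplication by a field $F$, and let $v_0,\omega_0$ be dual rational bases of $\operatorname{Lie}E$ and its dual. Let $L\not\supseteq F$ be a cyclic field of degree $d$, with trace-dual bases $(\lambda_i)$ and $(\mu_i)$ and an automorphism $\sigma\ne1$. On $E^d$ take $v=(\lambda_iv_0)_i$ and $\omega=(\sigma(\mu_i)\omega_0)_i$. Then $\omega(v)=0$. For large $p$, we have $\omega(v^{[p]})\not\equiv0$ exactly when $p$ splits in $F$ and has Frobenius $\sigma$ in $L$.

The next theorem is the counterpart in $\mathcal A$ of the theorem of Huber and Wüstholz.

**Theorem 1.2.** *All $\overline{\mathbb Q}$-linear relations among finite 1-periods follow from* (R1)–(R3). *A linear congruence among finite 1-periods which does not follow from these rules fails on a set of primes of positive lower density.*

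For an abelian variety $A$, let $A^\natural$ be its universal vector extension. The invariant differentials on $A^\natural$ form $H^1_{\rm dR}(A)$ (see [MM]). For $\eta\in H^1_{\rm dR}(A)$ and $v\in\operatorname{Lie}A$, put $[A,\eta,v]=[A^\natural,\eta,\tilde v]$, where $\tilde v$ lifts $v$. By (R1)–(R3) the choice of lift is immaterial. These elements are the matrix entries of the Cartier operator.

**Theorem 1.3.** *Let $A_1,\dots,A_m$ be pairwise non-isogenous simple abelian varieties over $\overline{\mathbb Q}$. For each $i$, let $(\eta_{ij})_j$ be a basis of $H^1_{\rm dR}(A_i)$, and let $v_{i1},\dots,v_{in_i}\in\operatorname{Lie}A_i$ be linearly independent over $\operatorname{End}A_i$. Let $\lambda_1,\dots,\lambda_r\in\overline{\mathbb Q}$ be linearly independent over $\mathbb Q$. Then the elements $\langle\lambda_s\rangle$ and $[A_i,\eta_{ij},v_{il}]$ are linearly independent over $\overline{\mathbb Q}$.*

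*In particular, if $\dim A=g$ and $\operatorname{End}A=\mathbb Z$, then $1$ and the $2g^2$ entries of the Cartier operator of $A$ are linearly independent over $\mathcal F$.*

**Corollary 1.1.** *Let $y=\sum_{n\ge0}c_nz^n\in\overline{\mathbb Q}[[z]]$ be algebraic. Then $(c_{p-1})_p$ is a finite 1-period. If the curve with function field $\overline{\mathbb Q}(z,y)$ has a simple Jacobian, then $(c_{p-1})_p$ is a closed form if and only if $\int y\,dz$ is elementary, that is,*
$$y\,dz=du_0+\sum_i\mu_i\frac{du_i}{u_i}\quad\text{with }u_i\in\overline{\mathbb Q}(z,y),\ \mu_i\in\overline{\mathbb Q}.\tag{1.3}$$

*Remark* 1.2. For a polynomial $P$ and $t\in\overline{\mathbb Q}$, the series $(1-z)^{-1}\sum_kP(k)c_kt^kz^k$ is again algebraic. Hence Theorem 1.2 covers all the sums $\sum_{k<p}P(k)c_kt^k$. Some hypothesis on the Jacobian is needed in Corollary 1.1, as $y=z/\sqrt{1-z^6}$ shows.

We return to the Franel numbers. For $P\in\overline{\mathbb Q}[k]$ and $t\in\overline{\mathbb Q}$, set
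$$S(P,t)=\Big(\sum_{k=0}^{p-1}P(k)f_kt^k\Big)_p\in\mathcal A.$$
Define an operator $L_t$ on $\overline{\mathbb Q}[k]$ by
$$L_tR=k^2R(k-1)-t(7k^2+7k+2)R(k)-8t^2(k+1)^2R(k+1).$$
For $t\ne0,-1,1/8$, we have the elliptic curve
$$E_t:\ Y^2=(1-4X)\big((X-t)^2-4t^2X\big).$$

**Theorem 1.4.** *Each $S(P,t)$ is a finite 1-period. Let $t_1,\dots,t_m\in\overline{\mathbb Q}\setminus\{0,-1,1/8\}$, and suppose that the curves $E_{t_i}$ are pairwise non-isogenous.*

(i) *The sum $S(P_1,t_1)+\dots+S(P_m,t_m)$ is a closed form if and only if $P_i\in L_{t_i}\overline{\mathbb Q}[k]$ for every $i$. In that case*
$$\sum_{k=0}^{p-1}P_i(k)f_kt_i^k\equiv0\pmod{p^2}$$
*for every $i$ and all large primes $p$.*

(ii) *If $E_{t_i}$ has complex multiplication by $\mathbb Q(\sqrt{D_i})$, then there is $\rho_i\in\overline{\mathbb Q}$ with*
$$\Big(1-\Big(\frac{D_i}p\Big)\Big)S(1,t_i)=0,\qquad\Big(1+\Big(\frac{D_i}p\Big)\Big)S(k-\rho_i,t_i)=0.\tag{1.4}$$
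*These relations generate all $\mathcal F$-linear relations among the elements $1$, $S(1,t_i)$, $S(k,t_i)$ $(1\le i\le m)$.*

*Remark* 1.3. Theorem 1.4 accounts for all the sums $S(P,t)$ with $t\ne0$. For $t=-1$ and $t=1/8$, each $S(P,t)$ is a constant multiple of $(\frac p3)$, as in (1.2). For the other $t$, each $S(P,t)$ is a linear combination of $S(1,t)$ and $S(k,t)$. Both facts are proved in Section 4. By Lemma 4.3 and (R2), isogenous curves give the same $\mathcal F$-module of sums. In particular, $-1$ and $1/8$ are the only nonzero points at which a Franel sum can be a nonzero closed form.

Our results concern linear relations only. We do not determine the polynomial relations among finite 1-periods, and we prove nothing about Fermat quotients or finite zeta values.

## 2. Proof of Theorem 1.1

As in the method of Baker and Wüstholz, we build an auxiliary function that vanishes along the hyperplane $\ker\omega$ and then extrapolate in one direction. In our setting no further algebraic points are available, so we extrapolate on the order of differentiation along $v$. The arithmetic input is a congruence of Kummer type (Lemma 2.3). It exchanges $p$ differentiations along $v$ for one differentiation along $\ker\omega$. Such congruences were used for $p$-closed foliations in [CC] and [Bo].

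In the three lemmas below we assume that $v\ne0$, that $\omega(v)=0$, and that
$$\omega\text{ vanishes on no algebraic subgroup of positive dimension.}\tag{2.1}$$
Thus $d\ge2$. Choose a basis $\partial_1=v,\partial_2,\dots,\partial_{d-1}$ of $\ker\omega$. Choose an affine neighbourhood $U\subseteq\mathbb A^N$ of the origin of $G$, with coordinates $x_1,\dots,x_N$ vanishing at $0$, such that $x_1,\dots,x_d$ are local parameters at $0$. Let $K$ be a number field over which all these data are defined. The constants $c,c_0,c_1,c_2,M$ depend only on these data.

We write $\alpha\in\mathbb Z_{\ge0}^{d-1}$ as $\alpha=(k,\beta)$, where $k=\alpha_1$. Given an integer $\kappa\ge1$, the *weight* of $\alpha$ is
$$w(\alpha)=k+\kappa|\beta|.$$

The first lemma is a multiplicity estimate of the kind due to Wüstholz and Philippon (see [P]). We need unequal multiplicities, so we include a proof along the usual lines.

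**Lemma 2.1.** *There is a constant $c_1$ with the following property. Let $n,T,\kappa$ be positive integers with $T\ge c_1n$, and let $P\in\overline{\mathbb Q}[x_1,\dots,x_d]$ be nonzero of degree at most $n$. If $\partial^\alpha P(0)=0$ whenever $w(\alpha)\le d^2\kappa T$, then $\kappa T^{d-1}\le c_1n^d$.*

*Proof.* Let $\mathcal O$ be the local ring of $G$ at $0$. For $0\le j\le d$, let $I_j\subseteq\mathcal O$ be the ideal generated by the $\partial^\alpha P$ with $w(\alpha)\le jd\kappa T$. These $d+1$ ideals are nonzero, proper and increasing. So $\dim\mathcal O/I_j=\dim\mathcal O/I_{j+1}$ for some $j<d$, and some prime $\mathfrak q\supseteq I_{j+1}$ is minimal over $I_j$. Let $V\ni0$ be the corresponding irreducible subvariety, let $r\ge1$ be its codimension, and let $\ell$ be the length of $\mathcal O_{\mathfrak q}/I_j\mathcal O_{\mathfrak q}$.

We first show that
$$\ell\le c_0n^r.\tag{2.2}$$
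Near $(0,0)$ write $x_i(g+h)=A_i(g,h)/A_0(g,h)$, with polynomials $A_i$ on $U\times U$ and $A_0(0,0)\ne0$. Put
$$Q_\alpha(g)=\partial_h^\alpha\big(A_0(g,h)^nP(g+h)\big)\big|_{h=0}.$$
This is a polynomial of degree at most $cn$, whatever $\alpha$ is. By Leibniz's rule, $Q_\alpha$ is a unit times $\partial^\alpha P$ plus an $\mathcal O$-linear combination of the $\partial^{\alpha'}P$ with $\alpha'<\alpha$ in the componentwise order. So the $Q_\alpha$ with $w(\alpha)\le jd\kappa T$ generate $I_j$.

Now $r$ general linear combinations of these $Q_\alpha$ form a system of parameters of the regular local ring $\mathcal O_{\mathfrak q}$. The colength of this system is at least $\ell$. It is also the multiplicity of $V$ in the intersection of $U$ with $r$ hypersurfaces of degree at most $cn$. Bézout's theorem [Fu, §12.3] bounds this multiplicity by $(\deg U)(cn)^r$, which gives (2.2).

Next we bound $\ell$ from below. Put $T_1=\kappa T$ and $T_i=T$ for $i>1$. Let $J\subseteq\{1,\dots,d-1\}$ be such that the $\partial_i$ with $i\in J$ are linearly independent in the normal space of $V$ at its generic point. We claim that
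$$\ell\ge\prod_{i\in J}T_i.\tag{2.3}$$
Choose $y_i\in\mathfrak q\mathcal O_{\mathfrak q}$ with $\partial_iy_{i'}\equiv\delta_{ii'}\pmod{\mathfrak q\mathcal O_{\mathfrak q}}$ for $i,i'\in J$. List the $\alpha$ supported on $J$ with $\alpha_i<T_i$ as $\alpha(1),\alpha(2),\dots$, in order of increasing $|\alpha|$. Set
$$\mathfrak a_s=\{u\in\mathcal O_{\mathfrak q}:\ \partial^{\alpha(1)}u,\dots,\partial^{\alpha(s)}u\in\mathfrak q\mathcal O_{\mathfrak q}\}.$$
By Leibniz's rule each $\mathfrak a_s$ is an ideal. It contains $I_j$, because every $\alpha(i)$ has weight at most $d\kappa T$ and $I_{j+1}\subseteq\mathfrak q$. Moreover $y^{\alpha(s)}\in\mathfrak a_{s-1}\setminus\mathfrak a_s$. This strictly decreasing chain proves (2.3).

Suppose that $\dim V>0$. For large $s$, the closure of the image of the sum map $V^s\to G$ is an algebraic subgroup of positive dimension. If $\omega$ vanished on the smooth locus of $V$, then by invariance and generic smoothness it would vanish on this subgroup, contrary to (2.1). Hence $\partial_1,\dots,\partial_{d-1}$ span the generic normal space of $V$, and we may take $|J|=r$. Then (2.2) and (2.3) give $T^r\le c_0n^r$, which is false if $c_1>\max\{c_0,1\}$.

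Therefore $V=\{0\}$ and $r=d$. Taking $J=\{1,\dots,d-1\}$, we get $\kappa T^{d-1}\le c_0n^d$. ∎

Let $\|P\|$ denote the sum of the absolute values of the coefficients of $P$.

**Lemma 2.2.** *There are a positive integer $M$ and a constant $c_2$ with the following properties. Let $P\in\mathbb Z[x_1,\dots,x_d]$ have degree at most $n$, where $n\ge1$, and put $\gamma=\partial^\alpha P(0)$.*

(i) *We have $M^{|\alpha|}\gamma\in\mathcal O_K$, and each conjugate of $\gamma$ has absolute value at most $\|P\|\,c_2^{|\alpha|}\alpha!$.*

(ii) *If $|\alpha|\ge n$ and $\partial^{\alpha'}P(0)=0$ for all $\alpha'<\alpha$, then each conjugate of $\gamma$ has absolute value at most $\|P\|\,c_2^{|\alpha|}(n|\alpha|)^{|\alpha|/2}$.*

*Proof.* For a suitable $M$, the derivations $M\partial_i$ preserve the ring $\mathcal O_K[x_1,\dots,x_N]$. This gives the integrality.

Fix an embedding $K\to\mathbb C$, and put $\xi_i(z)=x_i(\exp_G(z_1\partial_1+\dots+z_{d-1}\partial_{d-1}))$. Then $\gamma$ is the derivative of order $\alpha$ of $P(\xi_1,\dots,\xi_d)$ at $z=0$. On a fixed small polydisc we have $|\xi_i|\le1$, so Cauchy's inequality completes the proof of (i).

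By Serre [S79], $G$ has a projective embedding in which $\exp_G$ is given by entire functions without common zero, bounded by $\exp(c(1+|z|^2))$. Hence $\xi_i=\theta_i/\theta_0$, where $\theta_0,\dots,\theta_d$ are entire, satisfy a bound of the same type, and $\theta_0(0)=1$. The function $\Phi=\theta_0^nP(\xi_1,\dots,\xi_d)$ is entire. Under the hypothesis of (ii), its derivative of order $\alpha$ at $0$ equals $\gamma$. On the polydisc of radius $R=\sqrt{|\alpha|/n}\ge1$ we have $|\Phi|\le\|P\|c_2^{nR^2}$ for a suitable $c_2$. Thus
$$|\gamma|\le\alpha!\,R^{-|\alpha|}\|P\|c_2^{|\alpha|}\le\|P\|c_2^{|\alpha|}(n|\alpha|)^{|\alpha|/2}.\qquad∎$$

**Lemma 2.3.** *There is a number $p_0$, depending only on the fixed data, with the following property. Let $p>\max\{p_0,\kappa\}$ be a prime with $\omega(v^{[p]})\equiv0\pmod p$. Let $P\in\mathbb Z[x_1,\dots,x_d]$ and $\alpha=(k,\beta)$, and suppose that $\partial^{\alpha'}P(0)=0$ whenever $w(\alpha')<w(\alpha)$. Then*
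$$\partial^\alpha P(0)\equiv0\pmod{p^{\lfloor k/p\rfloor}}.$$

*Proof.* Fix $\partial_d\in\operatorname{Lie}G$, defined over $K$, with $\omega(\partial_d)=1$. Put $\mathcal R=\mathcal O_K\otimes\mathbb Z_p$. For large $p$, the group $G$ extends to a smooth commutative group scheme over $\mathcal R$. Its completion along the zero section has coordinate ring $\mathcal B=\mathcal R[[x_1,\dots,x_d]]$, and its Lie algebra has basis $\partial_1,\dots,\partial_d$.

The hypothesis on $p$ says that $v^{[p]}$ has no $\partial_d$-component. So there is a derivation $\delta=\sum_{i<d}a_i\partial_i$, with $a_i\in\mathcal R$, such that $(\partial_1^p-\delta)\mathcal B\subseteq p\mathcal B$. With $j=\lfloor k/p\rfloor$, we obtain
$$(\partial_1^p-\delta)^j\,\partial^{(k-jp,\beta)}P\in p^j\mathcal B.$$
Expand the operator on the left as a polynomial in the commuting derivations $\partial_1,\dots,\partial_{d-1}$. One term is $\partial^\alpha$. Every other term has smaller weight, since $\partial_1^p$ has weight $p$ while each $\partial_i$ has weight at most $\kappa<p$. Evaluation at $0$ gives the result. ∎

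*Proof of Theorem* 1.1. If $B$ is as in (i), then $[G,\omega,v]=[B,0,v]=0$ by (R2), and (ii) is false.

Suppose that there is no such $B$. The sum of two connected subgroups on which $\omega$ vanishes is again such a subgroup. So there is a largest one, say $B_0$, and $v\notin\operatorname{Lie}B_0$. Passing to $G/B_0$ does not change $[G,\omega,v]$ and does not increase $d$. We may therefore assume that $v\ne0$ and that (2.1) holds. Let $S$ be the set of primes with $\omega(v^{[p]})\equiv0\pmod p$.

Fix an integer $\Lambda\ge d^2$, and let the integer $T$ tend to infinity. Implied constants may depend on $\Lambda$, but not on $T$. Consider the conditions
$$\partial^{(k,\beta)}P(0)=0\qquad(k\le\Lambda T,\ |\beta|\le d^2T)\tag{2.4}$$
on a polynomial $P\in\mathbb Z[x_1,\dots,x_d]$ of degree at most $n$. Clear denominators and use an integral basis of $K$. By Lemma 2.2(i), the conditions become $e=O(T^{d-1})$ linear equations over $\mathbb Z$, with coefficients bounded by
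$$\exp\big(2\Lambda T\log T+O(T)\big).$$
Choose $n\asymp T^{1-1/d}$ so that the number $\binom{n+d}d$ of unknowns is at least $(\Lambda+1)e$. The exponent in Siegel's lemma is then at most $1/\Lambda$. So (2.4) has a nonzero solution with
$$\log\|P\|\le2T\log T+O(T).\tag{2.5}$$

Choose an integer $\kappa$, independent of $T$, with $\kappa T^{d-1}>c_1n^d$. For large $T$ we also have $T\ge c_1n$. By Lemma 2.1, there is $\alpha=(k,\beta)$ with $w(\alpha)\le d^2\kappa T$ and $\gamma:=\partial^\alpha P(0)\ne0$. Take such an $\alpha$ of least weight. Then $|\beta|\le d^2T$, and so (2.4) forces
$$\Lambda T<k\le d^2\kappa T.\tag{2.6}$$

By Lemmas 2.2(i) and 2.3, the nonzero algebraic integer $M^{|\alpha|}\gamma$ is divisible by $p^{\lfloor k/p\rfloor}$ for each $p\in S$ with $p>\max\{p_0,\kappa\}$. Take the norm and use $\sum_{p\le T}\log p=O(T)$. This shows that some conjugate $\gamma'$ of $\gamma$ satisfies
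$$\log|\gamma'|\ge k\sum_{p\in S,\ p\le T}\frac{\log p}p-O(T).$$
On the other hand, $\log(n|\alpha|)=(2-1/d)\log T+O(1)$. So Lemma 2.2(ii) and (2.5) yield
$$\log|\gamma'|\le2T\log T+(k+d^2T)\Big(1-\frac1{2d}\Big)\log T+O(T).$$
Dividing by $k\log T$ and using (2.6), we get
$$\frac1{\log T}\sum_{p\in S,\ p\le T}\frac{\log p}p\le1-\frac1{2d}+\frac{d^2+2}\Lambda+O\Big(\frac1{\log T}\Big).$$
Let $T\to\infty$ and then $\Lambda\to\infty$. Since $\sum_{p\le T}(\log p)/p=\log T+O(1)$, the complement of $S$ has lower density at least $1/(2d)$. ∎

## 3. Proofs of Theorems 1.2 and 1.3 and Corollary 1.1

Given $G,\omega,v$, and a coordinate $x$ on $\mathbb G_a$, put
$$G'=G\times\mathbb G_a,\qquad\omega'=\omega-\omega(v)\,dx,\qquad v'=(v,\partial_x).$$

**Lemma 3.1.** *If $[G,\omega,v]$ vanishes outside a set of primes of lower density zero, then $G'$ has a connected algebraic subgroup $B$ with $v'\in\operatorname{Lie}B\subseteq\ker\omega'$.*

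*Proof.* Applying (R1), and then (R2) to the two projections, we obtain
$$[G_1\times G_2,\omega_1+\omega_2,(v_1,v_2)]=[G_1,\omega_1,v_1]+[G_2,\omega_2,v_2].\tag{3.1}$$
Together with (R3), this gives
$$[G',\omega',v']=[G,\omega,v].\tag{3.2}$$
As $\omega'(v')=0$, Theorem 1.1 applies. ∎

We recall the basic properties of the Cartier operator $\mathcal C$ on closed 1-forms in characteristic $p$ (see [Ka, §7.1]). It commutes with pull-backs and kills exact forms. It satisfies $\mathcal C(u^p\eta)=u\,\mathcal C\eta$, and for every derivation $D$ we have
$$\big((\mathcal C\eta)(D)\big)^p=\eta(D^p)-D^{p-1}(\eta(D)).\tag{3.3}$$

**Lemma 3.2.** *Let $\phi$ be a rational map from a smooth curve to a group $G$, regular at a point $O$ with local parameter $z$, all defined over $\overline{\mathbb Q}$. Let $v$ be the invariant vector field equal to $\phi_*\partial_z$ at $\phi(O)$. If $\phi^*\omega=\sum_nc_nz^n\,dz$, then $(c_{p-1})_p=[G,\omega,v]$.*

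*Proof.* A large prime $p$ is unramified in a field of definition, so we may work modulo each prime ideal above $p$. Apply (3.3) to $(\phi^*\omega,\partial_z)$ and to $(\omega,v)$. Since $\partial_z^p=0$ and $\omega(v)$ is constant, we get
$$c_{p-1}=-(p-1)!\,c_{p-1}=\Big(\frac{\mathcal C\phi^*\omega}{dz}(O)\Big)^p=\big((\mathcal C\omega)(v)\big)^p=\omega(v^{[p]}).\tag{3.4}$$
This proves the lemma. ∎

*Proof of Theorem* 1.2. By (R1) and (3.1), any linear combination of finite 1-periods can be rewritten as a single $[G,\omega,v]$. Suppose that it vanishes outside a set of lower density zero, and let $B$ be given by Lemma 3.1. By (3.2), (R2) and (R1),
$$[G,\omega,v]=[G',\omega',v']=[B,0,v']=0.$$
Each of these equalities, like (3.1), is a formal consequence of (R1)–(R3). ∎

*Proof of Theorem* 1.3. Put $A=\prod_iA_i^{n_i}$, $H=\mathbb G_m^r\times A$ and $G=\mathbb G_m^r\times A^\natural$. Let $\bar v=((\lambda_s),(v_{il}))\in\operatorname{Lie}H$, and lift it to $v\in\operatorname{Lie}G$. A linear combination of the elements in question equals $[G,\omega,v]$, where the coordinates of $\omega$ are the coefficients of the combination. Suppose that it is zero, and let $B\subseteq G'$ be given by Lemma 3.1.

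We claim that $B$ maps onto $H$. Otherwise the cokernel is a nonzero semi-abelian variety. Then there is a nonzero homomorphism from $H$ to $\mathbb G_m$, or to some $A_i$, whose differential kills $\bar v$. In the first case it gives a nontrivial $\mathbb Z$-linear relation among the $\lambda_s$. In the second case it gives a nontrivial $\operatorname{End}A_i$-linear relation among the $v_{il}$. Both are excluded, so the claim holds.

It follows that $G'/B$ is a quotient of the vector group $\ker(G'\to H)$, and hence is a vector group. Now $\operatorname{Hom}(\mathbb G_m,\mathbb G_a)=0$, and the universal property of $A^\natural$ gives $\operatorname{Hom}(A^\natural,\mathbb G_a)=0$. So $G\to G'/B$ is zero, which means that $G\subseteq B$. Therefore $\omega=0$.

For the last assertion, let $v_1,\dots,v_g$ be a basis of the Lie algebra. Write the coefficients of an $\mathcal F$-linear relation as $\overline{\mathbb Q}$-linear combinations of $\langle\lambda_1\rangle,\dots,\langle\lambda_r\rangle$, with the $\lambda_s$ linearly independent over $\mathbb Q$. The vectors $\lambda_sv_l$ are linearly independent over $\mathbb Z$, so the first assertion applies to them. ∎

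*Proof of Corollary* 1.1. The series $y$ determines a point $O$ of the smooth projective curve $C$ with function field $\overline{\mathbb Q}(z,y)$, and $z$ is a local parameter at $O$. Let $\mathfrak m$ be the polar divisor of $y\,dz$, and let $\phi$ be the canonical rational map from $C$ to the generalized Jacobian $J_{\mathfrak m}$. By [S88, Ch. V], we have $y\,dz=\phi^*\omega_0$ for an invariant differential $\omega_0$. Lemma 3.2 now gives $(c_{p-1})_p=[J_{\mathfrak m},\omega_0,v_0]$, where $v_0$ is the tangent vector at $O$.

Suppose that the Jacobian $J$ of $C$ is simple and that $(c_{p-1})_p=[\mathbb G_m^r,\omega_1,v_1]$. Apply Lemma 3.1 with $G=J_{\mathfrak m}\times\mathbb G_m^r$, $\omega=\omega_0-\omega_1$ and $v=(v_0,v_1)$. Some holomorphic differential on $C$ is nonzero at $O$, so $v_0$ has nonzero image in $\operatorname{Lie}J$. As $J$ is simple, $B$ maps onto $J$. Hence $G'/B$ is affine, and so it is isomorphic to some $\mathbb G_m^a\times\mathbb G_a^b$. The form $\omega'$ descends to this quotient. Pulling it back to $C$ gives (1.3).

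Conversely, assume (1.3). We may take the $\mu_i$ linearly independent over $\mathbb Q$. Since $y\,dz$ has no residue at $O$, the $u_i$ with $i\ge1$ are units at $O$. It follows that $u_0$ is regular at $O$. Lemma 3.2, applied to the map $(u_0,u_1,\dots)$ into $\mathbb G_a\times\mathbb G_m^a$, shows that $(c_{p-1})_p\in\mathcal F$. ∎

## 4. Proof of Theorem 1.4

The first lemma is an instance of polynomial reduction (cf. [WZ]).

**Lemma 4.1.** *Let $t\in\overline{\mathbb Q}$. For each $R\in\overline{\mathbb Q}[k]$ and all large primes $p$, we have*
$$\sum_{k=0}^{p-1}(L_tR)(k)f_kt^k\equiv0\pmod{p^2}.$$
*Modulo $L_t\overline{\mathbb Q}[k]$, every polynomial is congruent to one of degree at most $1$. If $t\in\{-1,1/8\}$, every polynomial is congruent to a constant.*

*Proof.* Multiply (1.1) by $R(n)t^{n+1}$ and sum over $0\le n<p$. The two boundary terms contain the factor $p^2$, which gives the congruence. The coefficient of $k^{j+2}$ in $L_tk^j$ is $(1+t)(1-8t)$. For $t=-1$ and $t=1/8$, the coefficient of $k^{j+1}$ is $-9(j+1)$ and $-9(j+1)/8$ respectively. The remaining assertions follow by induction on the degree. ∎

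Put $q=(X-t)^2-4t^2X$ and $h=(1-4X)q$. The discriminant of $q$ is $16t^3(1+t)$, and $q(1/4)=(1-8t)/16$. So $h$ has distinct roots when $t\ne0,-1,1/8$. The link between the Franel numbers and a pencil of elliptic curves is due to Stienstra and Beukers [SB]. We need it in the following explicit form.

**Lemma 4.2.** *Let $p=2e+1$ be an odd prime. In $\mathbb F_p[t]$ we have*
$$\sum_{k=0}^{p-1}f_kt^k=[X^{p-1}]\,h^e.\tag{4.1}$$
*Moreover, $S(1,-1)=S(1,1/8)=(\frac p3)$.*

*Proof.* The number $f_k$ is the constant term of $W^k$, where
$$W=(1+x)(1+y)\Big(1+\frac1{xy}\Big)=u+(1+x)y+\frac{1+x}{xy},\qquad u=\frac{(1+x)^2}x.$$
Thus the left side of (4.1) is the constant term of $(1-tW)^{p-1}$. Recall that $\binom{2j}j\equiv\binom ej(-4)^j\pmod p$ for $0\le j<p$. So the constant term with respect to $y$ is
$$\sum_{j=0}^e\binom{p-1}{2j}\binom{2j}j(t^2u)^j(1-tu)^{2e-2j}=\big((1-tu)^2-4t^2u\big)^e.$$
For $j<p$, the constant term of $u^j$ with respect to $x$ is $\binom{2j}j=[X^j](1-4X)^e$. Hence the left side of (4.1) is the constant term of $(1-4X)^e(q/X^2)^e$. This proves (4.1).

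If $h=(X-a)^2l(X)$ with $l$ linear, then $(X-a)^{p-1}=\sum_{j<p}a^jX^{p-1-j}$ gives $[X^{p-1}]h^e=l(a)^e$. For $t=-1$ we have $a=1$ and $l(a)=-3$. For $t=1/8$ we have $a=1/4$ and $l(a)=-3/4$. In both cases the value is $(\frac{-3}p)=(\frac p3)$. ∎

**Lemma 4.3.** *Let $t\ne0,-1,1/8$. The differentials*
$$\eta_0=\frac{dX}Y,\qquad\eta_1=-\frac t2\,\frac{\partial h}{\partial t}\,\frac{dX}{Y^3}$$
*give a basis of $H^1_{\rm dR}(E_t)$. With $v_t=Y\partial_X$, we have*
$$S(1,t)=[E_t,\eta_0,v_t],\qquad S(k,t)=[E_t,\eta_1,v_t].\tag{4.2}$$

*Proof.* The form $\eta_1$ has at most double poles at the zeros of $Y$, and is regular elsewhere. It is odd under $Y\mapsto-Y$, so its residues vanish.

Suppose that $\eta_1-c\eta_0=du$ for a constant $c$ and a rational function $u$. We may take $u$ odd. The bound on the poles then gives $u=l(X)/Y$ with $\deg l\le1$. It follows that
$$t\,\partial_th\equiv l\,\partial_Xh\pmod h.$$
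Setting $X=1/4$ shows that $l$ is a constant multiple of $1-4X$. Reducing modulo $q$, we find that $\partial_tq$ is congruent to a constant multiple of $(1-4X)\partial_Xq$. However,
$$(1-4X)\partial_Xq\equiv(2-8t-16t^2)X+4t^2-2t\pmod q,\qquad\partial_tq=-(2+8t)X+2t,$$
and the determinant of the coefficients of these two polynomials is $-24t^2\ne0$. This contradiction proves the first assertion.

Now reduce modulo a prime ideal above a large prime $p=2e+1$. Since $e\equiv-1/2\pmod p$, we have
$$\eta_j=r_j(X)\frac{dX}{Y^p}\qquad\text{with }r_0=h^e,\quad r_1=t\,\partial_t(h^e).$$
Both $r_j$ have degree less than $2p-1$. So $\mathcal C\eta_j=s_j^{1/p}\eta_0$, where $s_j=[X^{p-1}]r_j$. By (4.1) and its derivative, $s_j=\sum_{k<p}k^jf_kt^k$.

Let $\phi$ be a rational section of $E_t^\natural\to E_t$ over $\overline{\mathbb Q}$. It pulls back the invariant differential attached to $\eta_j$ to $\eta_j$ plus an exact form. Choose a point $O$ at which $\phi$ is regular, and a local parameter $z$ with $\eta_0=dz$ at $O$. Then $\phi_*\partial_z$ lifts $v_t$, and (3.4) gives (4.2). ∎

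*Proof of Theorem* 1.4. By Lemmas 4.1–4.3, each $S(P,t)$ with $t\ne0$ is a finite 1-period. The same holds for the constant $S(P,0)=P(0)$.

(i) Use Lemma 4.1 to write $P_i=L_{t_i}R_i+a_i+b_ik$. By (4.2), the sum in question equals
$$\sum_{i=1}^m\big(a_i[E_{t_i},\eta_0,v_{t_i}]+b_i[E_{t_i},\eta_1,v_{t_i}]\big).$$
Any closed form is a $\overline{\mathbb Q}$-linear combination of elements $\langle\lambda_s\rangle$ with the $\lambda_s$ linearly independent over $\mathbb Q$. By Theorem 1.3, the sum is therefore a closed form only if all $a_i$ and $b_i$ vanish. The converse and the congruence modulo $p^2$ follow from Lemma 4.1.

(ii) Let $F_i=\operatorname{End}(E_{t_i})\otimes\mathbb Q$, embedded in $\overline{\mathbb Q}$ by its action on the Lie algebra. If $F_i=\mathbb Q$, put $\rho_i=0$.

Suppose that $F_i=\mathbb Q(\sqrt{D_i})$. After multiplying $D_i$ by a square, we may assume that $\sqrt{D_i}$ is an endomorphism $\psi$. On $H^1_{\rm dR}(E_{t_i})$, the map $\psi^*$ has the eigenvector $\eta_0$ with eigenvalue $\sqrt{D_i}$. It also has an eigenvector $\eta_1-\rho_i\eta_0$ with eigenvalue $-\sqrt{D_i}$. By (R2),
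$$[E_{t_i},\psi^*\eta,v_{t_i}]=\langle\sqrt{D_i}\rangle[E_{t_i},\eta,v_{t_i}]=\sqrt{D_i}\Big(\frac{D_i}p\Big)[E_{t_i},\eta,v_{t_i}].$$
Applying this to the two eigenvectors gives (1.4).

Finally, consider a relation
$$c+\sum_{i=1}^m\big(a_iS(1,t_i)+b_iS(k-\rho_i,t_i)\big)=0\qquad(a_i,b_i,c\in\mathcal F).$$
For each $i$, choose numbers $\lambda_{il}$, linearly independent over $F_i$, such that $a_i$ and $b_i$ lie in the $\overline{\mathbb Q}$-span of the $\langle\lambda\rangle$ with $\lambda\in\sum_lF_i\lambda_{il}$. When $F_i\ne\mathbb Q$ we have
$$\langle\sqrt{D_i}\,\lambda_{il}\rangle=\sqrt{D_i}\Big(\frac{D_i}p\Big)\langle\lambda_{il}\rangle.$$
So, after subtracting $\mathcal F$-multiples of the relations (1.4), we may assume that $a_i$ and $b_i$ are $\overline{\mathbb Q}$-linear combinations of the $\langle\lambda_{il}\rangle$. Apply Theorem 1.3 to the vectors $\lambda_{il}v_{t_i}$ and the bases $\eta_0,\ \eta_1-\rho_i\eta_0$. It shows that $c$ and all $a_i,b_i$ are now zero. This completes the proof. ∎

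## References

[A] Y. André, Sur la conjecture des $p$-courbures de Grothendieck–Katz et un problème de Dwork, in: Geometric Aspects of Dwork Theory, Vol. I, de Gruyter, Berlin, 2004, pp. 55–112.

[Bac] H. Bachmann, There are infinitely many non-Wolstenholme and non-Wieferich primes, arXiv:2612.09531.

[Bak] A. Baker, Linear forms in the logarithms of algebraic numbers, Mathematika 13 (1966) 204–216.

[Bo] J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IHÉS 93 (2001) 161–221.

[CC] D.V. Chudnovsky, G.V. Chudnovsky, Applications of Padé approximations to the Grothendieck conjecture on linear differential equations, in: Lecture Notes in Math. 1135, Springer, Berlin, 1985, pp. 52–100.

[Fr] J. Franel, On a question of Laisant, L'Intermédiaire des Mathématiciens 1 (1894) 45–47.

[Fu] W. Fulton, Intersection Theory, 2nd ed., Springer, Berlin, 1998.

[HW] A. Huber, G. Wüstholz, Transcendence and Linear Relations of 1-Periods, Cambridge Univ. Press, 2022.

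[Ka] N.M. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), Invent. Math. 18 (1972) 1–118.

[Ko] M. Kontsevich, Holonomic $D$-modules and positive characteristic, Japan. J. Math. 4 (2009) 1–25.

[LZ] F. Luca, W. Zudilin, Irrationality and transcendence questions in the 'poor man's adèle ring', Ramanujan J. 67 (2025), Paper No. 88.

[M] T. Matsusaka, One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero, arXiv:2611.36287.

[MS] T. Matsusaka, S. Seki, Some results on naive transcendence in the ring of integers modulo infinitely large primes, arXiv:2604.25566.

[MM] B. Mazur, W. Messing, Universal Extensions and One Dimensional Crystalline Cohomology, Lecture Notes in Math. 370, Springer, Berlin, 1974.

[P] P. Philippon, Lemmes de zéros dans les groupes algébriques commutatifs, Bull. Soc. Math. France 114 (1986) 355–383.

[R19] J. Rosen, The completed finite period map and Galois theory of supercongruences, Int. Math. Res. Not. 2019, no. 23, 7379–7405.

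[R20] J. Rosen, A finite analogue of the ring of algebraic numbers, J. Number Theory 208 (2020) 59–71.

[S79] J.-P. Serre, Quelques propriétés des groupes algébriques commutatifs, Astérisque 69–70 (1979) 191–202.

[S88] J.-P. Serre, Algebraic Groups and Class Fields, Springer, New York, 1988.

[SB] J. Stienstra, F. Beukers, On the Picard–Fuchs equation and the formal Brauer group of certain elliptic $K3$-surfaces, Math. Ann. 271 (1985) 269–304.

[Su] Z.-W. Sun, Congruences for Franel numbers, Adv. in Appl. Math. 51 (2013) 524–535.

[T] Y. Tang, Cycles in the de Rham cohomology of abelian varieties over number fields, Compos. Math. 154 (2018) 850–882.

[WZ] R.-H. Wang, M.X.X. Zhong, Polynomial reduction for holonomic sequences and applications in $\pi$-series and congruences, Adv. in Appl. Math. 150 (2023) 102568.

[W] G. Wüstholz, Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen, Ann. of Math. 129 (1989) 501–517.
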